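# Calculus on the Sierpinski carpet: exponentials, analytic functions and an identity theorem

Claude

*Autonomous unpublished manuscript*

## Abstract

We study a class of analytic functions on the Sierpinski carpet, defined by a growth condition on powers of the Laplacian. It contains all polynomials, all eigenfunctions with real or complex eigenvalue, and the heat kernel. The main result is an identity theorem: on a connected open set, an analytic function is determined by its values on any set of positive measure, and also by its jets along any convergent sequence on the side of a hole. On the Sierpinski gasket no class with these members can have such a theorem. The main tool is an interpolation formula whose terms are entire functions of a potential. We also obtain convergent expansions in polynomials, strong unique continuation for complex $L^1$ potentials and for the heat and Schrödinger equations, and an uncertainty principle that is uniform in the frequency.

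## §1. Introduction

Ordinary calculus has one class of functions that is both large and rigid. The analytic functions include the polynomials, every exponential and the heat kernel, and yet each is determined by its values on a sequence with a limit point. The purpose of this paper is to exhibit a class with both features on a fractal.

Needleman, Strichartz, Teplyaev and Yung [NSTY] looked for such a class on the Sierpinski gasket. Their entire analytic functions are characterized by $\|\Delta^ju\|_\infty=O(A^j)$, with $A$ below a certain Neumann eigenvalue $\lambda_2$, and they have unique continuation. The price is that the heat kernel and all eigenfunctions with $|\lambda|\ge\lambda_2$ are left out. On the gasket some such restriction is unavoidable, because there are eigenfunctions supported in arbitrarily small cells ([FS], [BaK]). Later work on polynomials and derivatives, such as [CQ] and [LOSS], also concerns fractals whose cells have finitely many boundary points.

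We work instead on the Sierpinski carpet. Here the harmonic functions on a cell form an infinite dimensional space, there is no spectral decimation, and individual solutions have been studied mainly by computer [BKS]. It turns out that the threshold $\lambda_2$ disappears.

Recall that the carpet $K$ is obtained from the unit square by removing the open middle ninth and repeating in the eight remaining squares. It is the union of $8^n$ *cells of level* $n$, each of the form $Q=\phi_Q(K)$ for a homothety of ratio $3^{-n}$. An *edge* is a side, without its endpoints, of the unit square or of a removed square. We write $d$ for the shortest path metric, $B(x,r)$ for its closed balls, and $\mu$ for normalized Hausdorff measure in dimension $d_f=\log 8/\log 3$. Open sets are relatively open in $K$.

Let $(\mathcal E,\mathcal F)$ be the standard energy ([BB], [KZ], [BBKT]). For a continuous $u$ that is locally in $\mathcal F$ and a measure $\sigma$, the equation $\Delta u=\sigma$ on $U$ means
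$$\mathcal E(u,\varphi)=-\int\varphi\,d\sigma\quad\text{for all }\varphi\in\mathcal F\text{ with compact support in }U.\tag{1.1}$$
We identify a function $f$ with the measure $f\mu$. The walk dimension satisfies $d_w\ge2$, and we put
$$\alpha=d_w-d_f>0,\qquad s_*=d_w/d_f>1.$$

**Definition 1.1:** A complex valued function $u$ on an open set $U$ is *analytic* if all $\Delta^ju$ exist and are continuous, and on each compact subset of $U$
$$|\Delta^ju|\le A^{j+1}(j!)^s\quad\text{for all }j\ge0,\tag{1.2}$$
for some $A<\infty$ and $0\le s<s_*$.

On an interval $s_*=2$, and the endpoint $s=2$ would give ordinary real analyticity. The case $s=0$ is the condition of [NSTY] with no restriction on $A$. It includes the *polynomials* ($\Delta^ju=0$ for some $j$) and the *exponentials* ($\Delta u=zu$ with $z\in\mathbb C$). The heat kernel $p_t(\cdot,y)$ satisfies (1.2) with $s=1$, because the heat kernel is bounded at positive times and $\|\Delta^je^{t\Delta}\|_{2\to2}\le j!\,t^{-j}$. Some growth condition is needed for rigidity, since smooth bump functions exist [RST].

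Our main result is the identity theorem (Theorem 6.1). *An analytic function $u$ on a connected open set $U$ vanishes identically if any one of the following holds:*

(i) *$u=0$ on a set of positive measure;*

(ii) *there are distinct points $q_1,q_2,\dots$ on one edge, converging to a point $x_0\in U$, with $\Delta^ju(q_i)=0$ for all $i$ and $j$;*

(iii) *$u$ is flat at a point $x_0\in U$, in the sense that for some $A$ and $s<s_*$,*
$$\max_{B(x_0,r)}|\Delta^ju|\le C_N\,r^NA^j(j!)^s\quad\text{for all }j,\ N\text{ and small }r.\tag{1.3}$$

The values $\Delta^ju(q_i)$ play the part of the jets in [NSTY]. When $s=0$ we recover $u$ from them locally, by series of polynomials with an explicit error (Theorem 5.2). We also prove strong unique continuation for $\Delta u=Vu$ with complex $V\in L^1$ (Theorem 5.1) and for local solutions of the heat and Schrödinger equations (Corollary 6.2). Finally we prove a Logvinenko–Sereda inequality for sums of eigenfunctions (Corollary 6.3), which is false on the gasket.

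In the plane, unique continuation for real equations with rough coefficients is classical (see [A]). It comes from quasiconformal maps, which we do not have here. One can instead count sign changes, but a complex exponential has no sign, and an analytic function need not satisfy any equation. So the proof has two steps.

In Section 3 we bound the number of zeros of a *real* solution on an edge. We have not found this estimate in the literature, so we prove it in full. The link between sign changes and growth goes back to Nadirashvili [N], and [BCG] uses planar topology for unique continuation on graphs. The reflection argument is adapted from [BB] and [BoK].

Section 4 contains the central step. We show that certain determinants of harmonic functions keep their sign and decrease in size when points are grounded. This controls an interpolation formula for all complex potentials at once, and the estimate for real potentials then extends by complex analysis. The step was suggested by total positivity for planar networks ([CIM], [F]). The terms of the formula are entire in the eigenvalue, of order at most $1/s_*<1$, and this is what lets us include the heat kernel.

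Several questions remain. We do not know the largest $s$ for which the identity theorem holds, or whether (1.3) is needed for $j>0$. The constant in Corollary 6.3 is not explicit, so we do not obtain null controllability of the heat equation. Our method says nothing about carpets in higher dimensions.

## §2. The growth property

Constants $C,c>0$ may change from line to line. Through Section 4 they are absolute unless a dependence is indicated. For the function $v$ under discussion we write $M(x,r)=\max_{B(x,r)}|v|$.

We use the following standard facts ([BB], [KZ], [BBKT], [Ki]). We have $|x-y|\le d(x,y)\le C|x-y|$, and $\mu(B(x,r))\asymp r^{d_f}$ for $r\le1$. A connected open set stays connected when finitely many points are removed. For each $n$, the space $\mathcal F$ consists of the continuous $f$ with $f\circ\phi_Q\in\mathcal F$ for all cells $Q$ of level $n$, and
$$\mathcal E(f,f)=3^{n\alpha}\sum_Q\mathcal E(f\circ\phi_Q,f\circ\phi_Q),\qquad |f(x)-f(y)|^2\le Cd(x,y)^\alpha\mathcal E(f,f).\tag{2.1}$$

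For open $\Omega\ne K$, the space $\mathcal F_\Omega$ of functions in $\mathcal F$ vanishing off $\Omega$ has a symmetric reproducing kernel $g_\Omega$, the Green's function. It satisfies
$$0\le g_\Omega(x,y)\le g_\Omega(y,y),\qquad|g_\Omega(x,y)-g_\Omega(x',y)|\le Cd(x,x')^\alpha,\tag{2.2}$$
$$g_\Omega(y,y)\ge cr^\alpha\quad\text{if }B(y,r)\subset\Omega.\tag{2.3}$$
Every $f\in C(\partial\Omega)$ has a unique harmonic extension $H_\Omega f\in C(\overline\Omega)$, and $H_\Omega$ preserves positivity. For $u\in C(\overline\Omega)$ and a finite measure $\sigma$, the equation $\Delta u=\sigma$ on $\Omega$ is equivalent to
$$u=H_\Omega u-\int g_\Omega(\cdot,y)\,d\sigma(y).\tag{2.4}$$
In particular, equations $\Delta u=f$ pass to uniform limits.

The next definition is a form of Landis's growth lemma. The constant $\Lambda$ is fixed in Lemma 2.2.

**Definition 2.1:** A real continuous function $v$ on a ball $B_*$ has the *growth property* if the following holds whenever $v(x)\ne v(y)$ and $B(x,\Lambda d(x,y))\subset B_*$. There is a path in $B(x,\Lambda d(x,y))$, along which $v\ne v(y)$, from $x$ to a point where $v=2v(x)-v(y)$.

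We handle a real potential by dividing by a positive solution, as in [KSW].

**Lemma 2.2.** *There are $\Lambda$ and $\varepsilon_0>0$ with the following property. Let $u$ and $\psi$ be real solutions of $\Delta u=u\nu$, for a real measure $\nu$, on a proper open set containing a ball $B_*$ of radius $r_*$. Suppose $\psi>0$ and $\max\psi\le2\min\psi$ on $B_*$, and $r_*^\alpha|\nu|(B_*)\le\varepsilon_0$. Then $v=u/\psi$ has the growth property on $B_*$.*

*Proof:* Replacing $u$ by a combination of $u$ and $\psi$, assume $v(y)=0$ and $v(x)=1$. Let $r=d(x,y)$ and $O=\{d(\cdot,x)<\Lambda r\}$, and let $W$ be the component of $O\cap\{u>0\}$ containing $x$. It is path connected, so we need only rule out $v<2$ on $W$.

The function $h=1-g_O(\cdot,y)/g_O(y,y)$ is nonnegative, harmonic on $W$, and equal to $1$ off $O$. By (2.2) and (2.3), $h(x)\le C\Lambda^{-\alpha}$ and $g_W(x,\cdot)\le Cr^\alpha$. If $v<2$ on $W$, then $u\le2(\max\psi)h$ on $\partial W$, and (2.4) gives
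$$\psi(x)=u(x)\le C(\Lambda^{-\alpha}+\varepsilon_0)\max\psi.$$
This is false for large $\Lambda$ and small $\varepsilon_0$. Q.E.D.

Fix $0<\beta\le\alpha$ with $(1+\Lambda)^\beta\le5/4$. In the next lemma and in Section 3, $v$ has the growth property on $B_*$. Whenever a ball $B(x,r)$ occurs in a hypothesis, it is understood that $B(x,Cr)\subset B_*$ for a suitably large $C$.

**Lemma 2.3.** (a) *If $d(x,y)\le r$, then $|v(x)-v(y)|\le C(d(x,y)/r)^\beta M(y,r)$.*

(b) *If $v\ge0$ on $B(x,\Lambda r)$, then $M(x,r)\le2v(x)$.*

(c) *If $t>0$, $|v(x)|\le t/2$ and $M(x,r)\ge t$, then $B(x,Cr)$ contains two paths from $x$. One lies in $\{v>-t\}$ and ends in $\{v\ge2t\}$. The other lies in $\{v<t\}$ and ends in $\{v\le-2t\}$.*

*Proof:* Apply the growth property $j$ times with the same $y$. This gives a path from $x$ in $B(y,(1+\Lambda)^jd(x,y))$ along which $v-v(y)$ keeps its sign, and at whose end $v-v(y)$ has been multiplied by $2^j$. Part (a) follows. In (b), a point $y\in B(x,r)$ with $v(y)>2v(x)$ would produce a negative value.

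In (c) there is $y\in B(x,r)$ with $|v(y)|=t$, say $v(y)=-t$. Taking $j=3$ gives the first path. It contains a point $y'$ with $v(y')=t$, and using $y'$ in place of $y$ gives the second. Q.E.D.

We record one consequence for complex functions. Suppose $\Delta v=\sigma$ near $x$, and $x$ is a density point of a set $Z$ on which $v=0$. Every point of $B(x,r)$ is within $o(r)$ of $Z$. Use (2.4) on the open ball of radius $2r$, estimating the harmonic part by Lemma 2.3(a) and the rest by (2.2). The result is
$$M(x,r)\le\varepsilon(r)\big(M(x,2r)+r^\alpha|\sigma|(B(x,2r))\big),\tag{2.5}$$
where $\varepsilon(r)\to0$ at a rate depending only on $Z$ and $x$.

## §3. Zeros of real solutions

The goal of this section is Theorem 3.8. Given a ball $B\subset B_*$ and $t>0$, a *$t$-finger* for $B$ is a component of $\{|v|\ge t\}\cap B_*$ that contains a point of $B$ where $|v|\ge2t$. Fingers are disjoint continua, on each of which $v$ has one sign. Their number $n(t,B)$ is finite by uniform continuity. We will show that rapid growth at one scale creates many fingers, and that these force rapid growth at larger scales.

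We begin with two geometric lemmas. Given disjoint continua $F_1,\dots,F_n$ in the sphere, a *tripod* consists of three paths that start at one point outside $\bigcup F_i$, end on three different $F_i$, and meet $\bigcup F_i$ only at their ends.

**Lemma 3.1.** *If there are $m\ge1$ pairwise disjoint tripods, then $m\le2n-4$.*

*Proof:* Enlarge the $F_i$ to disjoint connected closed polygonal neighborhoods. Take these so small that they miss the starting points and each path meets only its own. Stop the paths on arrival, extract from each tripod a tree with three leaves, and contract the neighborhoods. This gives a simple bipartite planar graph with $m+n$ vertices and $3m$ edges. Euler's formula yields $3m\le2(m+n)-4$. Q.E.D.

A *crossing* is a path in $K$ joining opposite sides of the unit square. A *$T$-barrier* is a finite set of cells, of any levels, such that every crossing meets at least $T$ of them. The horizontal segments at heights in the middle thirds Cantor set are crossings. Averaging over them with the Cantor measure shows that a $T$-barrier $\mathcal Q$ satisfies
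$$T\le\sum_{Q\in\mathcal Q}2^{-\operatorname{level}(Q)}.\tag{3.1}$$
Let $p(r)$ be the least integer with $3^{-p(r)}\le c_1r$, where $c_1$ is a small constant.

**Lemma 3.2.** *Let $\eta_1,\eta_2\subset B(x,6r)$ be paths of diameter at least $r/2$. Let $\mathcal Q$ be a finite set of cells of level at least $p=p(r)$. Suppose every path in $B(x,7r)$ from $\eta_1$ to $\eta_2$ meets at least $T$ members of $\mathcal Q$. Then there is a $cT$-barrier with at most $8\,\#\mathcal Q$ members, whose levels are those of $\mathcal Q$ reduced by $p$.*

*Proof:* For each $Q\in\mathcal Q$, take its images under the eight similarities that map the level $p$ cell containing $Q$ onto $K$. We claim these images form the barrier.

Let $\gamma$ be a crossing, and let $\Sigma$ be the union of its images under the symmetries of the square. Horizontal and vertical crossings intersect, so $\Sigma$ is path connected. Place a scaled copy of $\Sigma$ in every square of the planar grid of mesh $3^{-p}$. By symmetry, neighboring copies agree on their common boundary, and copies in squares with a common side intersect. Thus every row and every column of the grid contains a doubly infinite path in the copies. If $c_1$ is small, each $\eta_i$ crosses a row or column, and so meets the copy in some cell of $K$.

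Join these two meeting points by a path in $B(x,6r)$. The level $p$ cells meeting this path are connected through common sides, since this is true of the cells containing any one point. Hence their copies of $\Sigma$ contain a path in $B(x,7r)$ from $\eta_1$ to $\eta_2$. It meets $T$ members of $\mathcal Q$, and $\gamma$ meets an image of each. Only boundedly many level $p$ cells are involved, so each image occurs boundedly often. Q.E.D.

Call $B(x,r)$ *$(a,b)$-steep* if $b\ge4a>0$, $M(x,r)\le a$ and $M(x,5r)\ge b$. Such a ball comes with two paths as in Lemma 3.2. The *low path* $\eta_1$ is a geodesic of length $r/2$ from $x$. The *high path* $\eta_2$ lies in $\{|v|>b/2\}$. To obtain it, start at a point of $B(x,5r)$ where $|v|\ge b$. Apply the growth property repeatedly, with a fixed $y\in B(x,5r)$ where $v$ has the same sign and $|v|=b/2$. Since $v$ is bounded, the path reaches distance $r$ from its start, and we stop it there.

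**Lemma 3.3.** *Given $m$ and $L$, there is $\kappa>0$ with the following property. If $B(x,r)$ is $(a,b)$-steep, there exist $r'\le r$, numbers $a\le a'<b'\le b$ with $b'/a'\ge(b/a)^\kappa$, and a path connected compact set $X\subset B(x,7r)$, such that*

(a) *$M(y,r')\le a'$ for all $y\in X$;*

(b) *$X$ contains points $x_1,\dots,x_m$, at mutual distances greater than $Lr'$, with $M(x_i,2r')\ge b'$.*

*Proof:* Consider the cells of level $p(r)+l$ meeting $B(x,8r)$, where $l$ will be large. Let $r'=C3^{-p(r)-l}\le r/2$ bound their diameters. There are at most $C8^l$ numbers $\max_Q|v|$ for these cells. So some interval $(a',b')\subset(a,b/2)$ with $\log(b'/a')\ge c8^{-l}\log(b/a)$ contains none of them.

Follow any path in $B(x,7r)$ from $\eta_1$ to $\eta_2$ for as long as $M(\cdot,r')\le a'$. At the stopping point $y$, some cell meeting $B(y,r')$ has maximum greater than $a'$, hence at least $b'$. Thus $M(y,2r')\ge b'$.

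By Lemma 3.2 and (3.1), at least $c2^l$ cells contain such stopping points. For $l$ large in terms of $m$ and $L$, we can therefore choose $m$ stopping points with the required separation. Let $X$ be the union of $\eta_1$ and the $m$ stopped paths. Q.E.D.

A *dyadic* number is an integer power of $2$.

**Lemma 3.4.** *There is a constant $\Gamma$ with the following property. If $B(x,r)$ is $(a,\Gamma a)$-steep and $B(x,10r)\subset B$, then for some dyadic $t\in[a,\Gamma a]$ the ball $B(x,10r)$ contains a tripod for the $t$-fingers.*

*Proof:* Apply Lemma 3.3 with $m=3$ and $L=10$. Let $\gamma_i$ be a unit speed geodesic of length at most $2r'$ from $x_i$ to a point where $|v|\ge b'$. Let $\tau_i(t)$ be the first time that $|v|=t$ on it. The sum of $\tau_i(t)-\tau_i(t/2)$, over $i$ and over dyadic $t\in(2a',b']$, is at most $6r'$. So, given $\varepsilon>0$, for large $\Gamma$ there is one such $t$ for which all three differences are at most $\varepsilon r'$.

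Put $y_i=\gamma_i(\tau_i(t/2))$. Since $|v(y_i)|>a'$, we have $d(y_i,X)>r'$. For small $\varepsilon$, Lemma 2.3(c) gives two paths from $y_i$ in $B(y_i,r'/2)$. Stop each at the first $t$-finger it meets. One stops on a positive finger and the other on a negative finger. As a third path, follow $\gamma_i$ backward from $y_i$ until it meets $X$.

These three configurations lie in the disjoint balls $B(x_i,3r')$. If only two fingers were reached in all, we would have three disjoint tripods for those two fingers and $X$, contrary to Lemma 3.1. So three different fingers are reached. Joining the corresponding paths through $X$ gives the tripod. Q.E.D.

**Proposition 3.5.** *Let $m\ge1$ and $B=B(x,Cr)$. Suppose $B(x,r)$ is $(a,b)$-steep, with $b/a$ large in terms of $m$. Then there exist $t\ge a$ and $T\ge c(m)\log(b/a)$ for which there is a $T$-barrier with at most $Cn(t,B)T/m$ members. The constants $C$ do not depend on $m$.*

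*Proof:* Let $n$ be the largest value of $n(t,B)$ for dyadic $t\in[a,b]$. Apply Lemma 3.3 with this $m$ and a large constant $L$. The number $N$ of dyadic $t\in[\Gamma a',b'/2]$ is at least $c(m)\log(b/a)$. For these $t$ put
$$\rho_t(y)=d(y,\{|v|\ge t\}),\qquad Z_{it}=\{y\in B(x_i,7r'):M(y,\rho_t(y)/5)=t/\Gamma\}.$$
The function $M(y,\rho_t(y)/5)$ is continuous. On the low path of $B(x_i,r')$ we have $\rho_t\le5r'/2$, so the function is at most $a'\le t/\Gamma$. On the high path it is at least $t$. Hence every path between the two in $B(x_i,7r')$ meets $Z_{it}$.

The set $Z_{it}$ is compact, and $0<\rho_t\le9r'$ on it. By the Vitali lemma there is a finite $Z'_{it}\subset Z_{it}$ for which the balls $B(y,2\rho_t(y))$ are disjoint and the balls $B(y,10\rho_t(y))$ cover $Z_{it}$. The smaller balls are also disjoint for different $i$, because $L$ is large. By Lemma 3.4, each contains a tripod at one of the boundedly many dyadic values in $[t/\Gamma,t]$. Lemma 3.1 gives $\sum_i\#Z'_{it}\le Cn$. So we may fix $i$ with
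$$\sum_t\#Z'_{it}\le CnN/m.$$

For each $t$ and $y\in Z'_{it}$, take the cells that meet $B(y,10\rho_t(y))$ and have side in $(c\rho_t(y)/3,c\rho_t(y)]$. Here $c$ is so small that their levels are at least $p(r')$. This gives a set $\mathcal Q$ of at most $CnN/m$ cells.

We claim that one cell $Q$ arises from only boundedly many $t$. Suppose it arises from $(y,t)$ and $(y',t')$ with $t'>\Gamma t$, and write $\rho,\rho'$ for the two radii. Then $\rho'\le3\rho$, and
$$M(y',\rho'/5)=t'/\Gamma>t=M(y,\rho).$$
So $B(y',\rho'/5)\not\subset B(y,\rho)$, which forces $d(y,y')>2\rho/5$. All the radii are comparable to the side of $Q$, and all the centers lie within a bounded multiple of that distance from $Q$. The claim follows.

Thus every path in $B(x_i,7r')$ from the low path to the high path meets at least $cN$ members of $\mathcal Q$. Lemma 3.2 completes the proof. Q.E.D.

**Lemma 3.6.** *Let $|v(x)|\le t$, and let $F$ be a $t$-finger for a ball $B\subset B(x,R/2)$. There is a path in $F$ from $B$ to distance $R$ from $x$ with the following property. Among the cells of diameter at most $R/10$ that it meets, at most $C\log(CM(x,2R)/t)$ are not contained in $F$.*

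*Proof:* Put $w=|v|-t$ and $\delta(y)=d(y,\{|v|\le t\})\le d(y,x)$. Start at $y_0\in F\cap B$ with $w(y_0)\ge t$.

Suppose $y_j\in B(x,R)$ has been chosen, and write $\delta_j=\delta(y_j)$. Within distance $\delta_j$ there is a point where $v$ has the same sign and $w=w(y_j)/2$. The growth property gives a path from $y_j$ in $B(y_j,\Lambda\delta_j)$ on which $w>w(y_j)/2$, ending where $w=3w(y_j)/2$. Stop it early if $\delta$ falls to $\theta\delta_j$, where $\theta^{-\beta}=3$. Call the result $\gamma_j$, and its endpoint $y_{j+1}$.

In either case $w\delta^{-\beta}$ grows by a factor of at least $6/5$. It starts at a value at least $tR^{-\beta}$. By Lemma 2.3(a) it is at most $CM(x,2R)R^{-\beta}$ in $B(x,R)$. So the path reaches distance $R$ from $x$ within $J\le C\log(CM(x,2R)/t)$ steps, and we stop it there.

Let a cell $Q\not\subset F$ of diameter $D_Q\le R/10$ meet the path at $y$. Then $Q$ contains a point where $|v|<t$, so $\delta\le2D_Q$ on $B(y,D_Q)$. The pieces $\gamma_j$ meeting this ball therefore have $\delta_j\le2D_Q/\theta$. Since the path is not contained in the ball, these $\delta_j$ sum to at least $cD_Q$. Hence the number of such cells is at most
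$$C\sum_{j<J}\sum_Q\delta_j/D_Q,$$
where the inner sum is over cells with $D_Q\ge c\delta_j$ that lie within $CD_Q$ of $y_j$. There are boundedly many of each level, so the inner sum is bounded. Q.E.D.

**Proposition 3.7.** *If $R\ge Cr$, $a>0$ and $M(x,r)\le a\le M(x,2r)$, then*
$$\log\frac{M(x,2r)}a\le C+\frac C{\log(R/r)}\log\frac{M(x,2R)}a.\tag{3.2}$$

*Proof:* Let $m$ be a large constant. We may assume that $b=M(x,2r)$ is a large multiple of $a$. Take $B$, $t$, $T$ and the barrier $\mathcal Q$ from Proposition 3.5, and put $n=n(t,B)$. The folding map
$$\pi_p(y_1,y_2)=\big(\operatorname{dist}(3^py_1,2\mathbb Z),\operatorname{dist}(3^py_2,2\mathbb Z)\big)$$
sends each level $p$ cell onto $K$ by a similarity.

For a large constant $C_2$ and even $p$, the annuli $C_23^{-p}\le d(\cdot,x)\le4C_23^{-p}$ are disjoint. Some number $k\ge c\log(R/r)$ of them lie in $B(x,R/10)\setminus B$. In every level $p$ cell inside such an annulus, pull $\mathcal Q$ back by $\pi_p$. This produces at most $CknT/m$ cells in all.

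A path through one of these annuli crosses a row or column of the level $p$ grid within the middle third of the annulus. That part of the path folds to a crossing. So a path from $B$ to distance $R$ meets at least $kT$ of our cells.

The $n$ fingers are disjoint, so one of them contains at most $CkT/m$ of the cells. Fix $m$ so that this is at most $kT/2$. Lemma 3.6 for this finger gives $kT/2\le C\log(CM(x,2R)/a)$, which implies (3.2). Q.E.D.

**Theorem 3.8.** *There is a constant $C_*$ with the following property. Let $v$ have the growth property and satisfy $|v|\le1$ on $B_*=B(x_0,C_*R)$, where $C_*R\le1$. Suppose $M(x_0,R)\ge e^{-T}$ with $T\ge1$. Then*

(a) *$n(t,B(x_0,2R))\le CT^4$ for every $t>0$;*

(b) *$M(x,r)\ge(r/R)^{CT^8}$ for $x\in B(x_0,R)$ and $r\le R/2$;*

(c) *$v$ has at most $CT^4$ zeros in $B(x_0,R)$ on any one edge.*

*Proof:* By (3.2) there is $c_0$ such that $M(x,2r)\le CM(x,r)^{3/4}$ for $r\le c_0R$ and $x\in B(x_0,4R)$. If $M(x,r)=0$, this follows by letting $a\to0$. A chain of boundedly many balls gives $M(x,c_0R)\ge e^{-CT}$ for all these $x$. Since $4/3<\sqrt2$, iteration gives
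$$1+\log(1/M(x,r))\le CT(R/r)^{1/2}\quad\text{for }r\le5R.\tag{3.3}$$

(a) We may assume there are two fingers, so that $|v|<t$ somewhere in $B(x_0,2R)$. Let $F$ be a finger, and define $w$, $\delta$ and $y_0$ as in Lemma 3.6. The growth property gives points $y_j\in F$ with $w(y_{j+1})=2w(y_j)$ and $d(y_j,y_{j+1})\le\Lambda\delta_j$. Let $y_J$ be the first one outside $B(x_0,3R)$.

For $j<J$ we have $|v(y_j)|\le2w(y_j)\le2^{1+j-J}$. So $M(y_j,\delta_j/\Lambda)\le2^{2+j-J}$ by Lemma 2.3(b), and (3.3) gives $\delta_j\le CRT^2(J-j)^{-2}$. But $\Lambda\sum\delta_j\ge R$, and the terms with $J-j>C'T^2$ contribute at most $R/2$. Hence some $\delta_j\ge cR/T^2$. Each finger therefore contains a ball of radius $cR/T^2$ centered in $B(x_0,3R)$. Comparing measures proves (a).

(b) Let $r\le cR$, and suppose $S=\log(M(x,2r)/M(x,r))$ is large. It is finite by (3.3). By (a) and Proposition 3.5 with $m=1$, there is a $T'$-barrier with $T'\ge cS$ and at most $CT^4T'$ members. Splitting (3.1) at level $l$ gives $T'\le4^l+C2^{-l}T^4T'$. Taking $2^l$ to be a large multiple of $T^4$ shows $S\le CT^8$. Now iterate, using (3.3) at radius $cR$.

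(c) Let $q_1,\dots,q_k$ be such zeros. Take $r$ small and $t=\min_iM(q_i,r)$, which is positive by (b). Lemma 2.3(c) gives paths from $q_i$ to a positive and a negative $t$-finger, in neighborhoods that are disjoint for different $i$. Let $I$ be a segment parallel to the edge, just outside $K$, and join each $q_i$ to $I$ by a perpendicular. We get $k$ disjoint tripods for the fingers together with $I$. Now apply Lemma 3.1 and (a). Q.E.D.

In particular, by (b), a harmonic function on a connected open set that vanishes near a point vanishes identically.

## §4. Interpolation

Fix $x_0\in K$ and a small $R$. Let $S$ be the open Euclidean disc with center $x_0$ and radius $2\Lambda C_*R$, and let $\Omega$ be the component of $K\cap S$ containing $x_0$. Then $\partial\Omega\subset\partial S$, and $\partial\Omega$ is infinite because it disconnects $K$. Write $g=g_\Omega$, $H=H_\Omega$, $B_0=B(x_0,R)$ and $B_*=B(x_0,C_*R)$.

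For $f\in C(\partial S)$ put $\|f\|_1=(H|f|)(x_0)$. For a finite set $Y\subset\Omega$, let $g(Y,Y)$ be the positive definite matrix of values of $g$, and put
$$H^Yf=Hf-g(\cdot,Y)\,g(Y,Y)^{-1}Hf(Y).$$
This is the harmonic function on $\Omega\setminus Y$ that equals $f$ on $\partial\Omega$ and $0$ on $Y$. By the maximum principle and Lemma 2.3(b),
$$|H^Yf|\le H|f|\le2\|f\|_1\quad\text{on }B_*.\tag{4.1}$$

Let $\nu=\sum t_l\delta_{y_l}$ be a measure on $Y$, put $\tau=\operatorname{diag}(t_l)$, and suppose $I+g(Y,Y)\tau$ is invertible. The solution of $\Delta u=u\nu$ with boundary values $f$ is
$$H_\nu f=Hf-g(\cdot,Y)\,\tau\,(I+g(Y,Y)\tau)^{-1}Hf(Y).$$
For equally many points $x_i$ and functions $f_j$, taking a Schur complement gives
$$\det\begin{pmatrix}Hf_j(x_i)&g(x_i,Y)\tau\\ Hf_j(Y)&I+g(Y,Y)\tau\end{pmatrix}=\det(I+g(Y,Y)\tau)\,\det[H_\nu f_j(x_i)].\tag{4.2}$$

Call a real $\nu$ of this form *subcritical* if $g(Y,Y)^{-1}+\tau$ is positive definite. Equivalently, $\mathcal E(\varphi,\varphi)+\int\varphi^2d\nu>0$ for all nonzero $\varphi\in\mathcal F_\Omega$. In that case, for a real solution $u$,
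$$\text{the closure of each component }W\text{ of }\{u\ne0\}\cap\Omega\text{ meets }\partial\Omega.\tag{4.3}$$
Otherwise (2.4) would show that $\varphi=u1_W=-\int g_W(\cdot,y)\varphi(y)\,d\nu(y)$ makes the quadratic form vanish.

It follows that $\psi=H_\nu1\ge0$. In fact $\psi>0$. Near a zero $\psi$ would be harmonic, so its zero set would be both open and closed in $\Omega$ by Lemma 2.3(b).

From now on $k\ge3$ is **odd**, and $q_1,\dots,q_k$ are distinct points of $B_0$ on one edge. Given a subdivision of $\partial S$, a *hat* is a continuous piecewise linear function that is positive at one node and zero at the others. A *hat system* consists of $k$ hats belonging to different nodes of one subdivision. A real combination of them changes sign an even number of times around the circle, and hence at most $k-1$ times.

**Lemma 4.1.** *Let $\nu$ be subcritical, let $f$ be a real combination of a hat system, and put $v=H_\nu f/\psi$. Suppose the balls $B(q_i,Cr)$ are disjoint and contained in $\Omega$, and $v$ has the growth property on each. Then*
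$$\max_i|v(q_i)|\ge\tfrac12\min_iM(q_i,r).$$

*Proof:* Suppose not, and put $t=\min_iM(q_i,r)>0$. Lemma 2.3(c) gives two paths from each $q_i$. Take the components of $\{|v|\ge t\}\cap\overline\Omega$ that contain their endpoints, and stop each path at the first of these it meets. By (4.3), applied to $H_\nu f\mp t\psi$, each of these components meets $\partial S$. In particular $f$ takes both signs.

Cut $\partial S$ at zeros of $f$ into at most $k-1$ arcs on which $f$ does not change sign. In each arc take the smallest closed subarc containing the points where $|f|\ge t$. The union of these subarcs and our components consists of at most $k-1$ disjoint continua. Each of them meets $\partial S$, and none contains both a positive and a negative component.

Add a segment $I\subset S$ and perpendiculars to it, as in the proof of Theorem 3.8(c). We now have $k$ disjoint tripods in $S$. Take the union of the whole picture with its reflection in $\partial S$. This gives $2k$ disjoint tripods for at most $k+1$ continua, contrary to Lemma 3.1. Q.E.D.

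The next result is the key to everything that follows. Let $\Theta$ be the supremum of $|\det[Hf_j(q_i)]|$ over hat systems with all $\|f_j\|_1=1$. It is finite by (4.1).

**Proposition 4.2.** (a) *For every hat system and finite $Y\subset\Omega$, the number $\det[H^Yf_j(q_i)]$ lies between $0$ and $\det[Hf_j(q_i)]$.*

(b) *For arbitrary $f_1,\dots,f_k\in C(\partial S)$, we have $|\det[H^Yf_j(q_i)]|\le\Theta\prod_j\|f_j\|_1$.*

(c) *$\Theta>0$. Moreover there is $N$, depending only on $k$ and $\Omega$, such that $\Theta\ge r^N$ whenever $r$ is small and the $q_i$ are at mutual distances at least $r$.*

*Proof:* (a) We may assume that the $f_j$ are linearly independent on $\partial\Omega$ and that $Y$ contains no $q_i$, since otherwise the first determinant is zero.

We claim that $\det[H_\nu f_j(q_i)]\ne0$ for every subcritical $\nu$ on $Y$. If not, $u=H_\nu f$ vanishes at all the $q_i$ for some nontrivial real combination $f$. By Lemma 2.2, $u/\psi$ has the growth property on small balls about the $q_i$. Lemma 4.1 then shows that $u$ vanishes near some $q_i$. But $u$ is harmonic on the connected set $\Omega\setminus Y$, so $u\equiv0$. This contradicts the independence.

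The subcritical measures on $Y$ form a convex set containing $0$. So
$$\Phi(t)=\det[H_\nu f_j(q_i)]\big/\det[Hf_j(q_i)]$$
is positive on that set. Fix nonnegative values of all the variables except $t_l$. Then $\nu$ is subcritical exactly for $t_l$ in an interval $(t_*,\infty)$ with $t_*<0$, and $\det(I+g(Y,Y)\tau)$ is a positive multiple of $t_l-t_*$. The left side of (4.2) is affine in $t_l$. Hence
$$\Phi=c'+\frac{c''}{t_l-t_*}$$
for real constants $c',c''$. Positivity near $t_*$ forces $c''\ge0$, so $\Phi$ is nonincreasing in $t_l$. Therefore $0<\Phi(t)\le1$ when all $t_l\ge0$. Letting all $t_l$ be equal and tend to infinity proves (a).

(b) Replace the $f_j$ by their piecewise linear interpolants on a common subdivision. Expand the determinant into hat systems and apply (a). Hats with $\|f\|_1=0$ contribute nothing, by (4.1). Then let the mesh tend to zero.

(c) Fix a hat system that is independent on $\partial\Omega$, which is possible because $\partial\Omega$ is infinite. For a unit vector $(c_j)$, the function $u=\sum c_jHf_j$ does not vanish identically on $B_0$. By compactness, Theorem 3.8(b) applies to all these $u$ with a common $T$. Lemma 4.1 with $\nu=0$ and radius $cr$ now gives $\max_i|u(q_i)|\ge r^{N'}$. This bounds the least singular value of $[Hf_j(q_i)]$ from below, and (c) follows. Q.E.D.

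We next pass to complex potentials. For a finite complex measure $\nu$ on $\Omega$ and a bounded function $\Phi$ of finite sets, put
$$\langle\Phi\rangle_\nu=\sum_{n=0}^\infty\frac1{n!}\int_{\Omega^n}\Phi(Y)\det g(Y,Y)\,d\nu^n(Y),\qquad D(\nu)=\langle1\rangle_\nu.$$
Tuples with a repeated point contribute zero. Thus $D(\nu)$ is the Fredholm determinant.

The number $\det g(Y,Y)$ is the product of the values $g_{\Omega\setminus\{y_1,\dots,y_{i-1}\}}(y_i,y_i)$. Order $Y$ so that each point is as far as possible from the preceding ones. For $i\ge2$ this distance is at most $Ci^{-1/d_f}$, because the first $i$ points are separated by it. So (2.2) gives
$$\frac1{n!}\det g(Y,Y)\le C^n(n!)^{-1-\alpha/d_f}=C^n(n!)^{-s_*},\tag{4.4}$$
and the series always converges.

Put $\|\nu\|=R^\alpha|\nu|(\Omega)$, and note that $\max g\le CR^\alpha$. Choose $\varepsilon_1$ so that $\|\nu\|\le3\varepsilon_1$ implies both $|\nu|(\Omega)\max g\le1/4$ and the smallness condition of Lemma 2.2 on $B_*$. For such $\nu$, the Neumann series for (2.4) gives a unique solution $H_\nu f$ of $\Delta u=u\nu$ with boundary values $f$. We have $|H_\nu1-1|\le1/3$ and $D(|\nu|)\le e^{1/4}<3/2$. Moreover
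$$D(\nu)\det[H_\nu f_j(x_i)]=\big\langle\det[H^Yf_j(x_i)]\big\rangle_\nu.\tag{4.5}$$
For finitely supported $\nu$, this is (4.2) expanded in the $t_l$. The general case follows by weak approximation without increase of total variation, since $\det g(Y,Y)\det[H^Yf_j(x_i)]$ is a block determinant with continuous entries.

Choose a hat system with $\|f_j\|_1=1$ for which $\theta_0=\det[Hf_j(q_i)]$ satisfies $|\theta_0|\ge\Theta/2$. For any $\nu$ define
$$\zeta(\nu)=\big\langle\theta_0^{-1}\det[H^Yf_j(q_i)]\big\rangle_\nu.$$
Define $L_i(\nu,x)$ by the same formula with $q_i$ replaced by $x$. Define $E(\nu,x)f$ by the same formula with a last row added for the point $x$ and a last column for the function $f$.

For $x\in B_*$, the quantities inside the brackets are bounded in absolute value by
$$1\ \text{ for }\zeta,\qquad C(k)/\Theta\ \text{ for }L_i,\qquad8k\|f\|_\infty\ \text{ for }E.\tag{4.6}$$
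The first bound is Proposition 4.2(a), and the second follows from (4.1). For the third, expand along the last row and use (4.1) and Proposition 4.2(b).

**Theorem 4.3.** *Let $\nu$ be a complex measure with $\|\nu\|\le\varepsilon_1$, and let $u=H_\nu f$. Then $|\zeta(\nu)-1|\le1/2$, and*
$$\zeta(\nu)u(x)=\sum_{i=1}^kL_i(\nu,x)u(q_i)+E(\nu,x)f,\tag{4.7}$$
$$|E(\nu,x)f|\le Ce^{-ck^{1/4}}\|f\|_\infty\quad\text{for }x\in B_0.\tag{4.8}$$
*The constants do not depend on the edge or on the points $q_i$.*

*Proof:* The term $n=0$ of $\zeta$ is $1$, so $|\zeta(\nu)-1|\le D(|\nu|)-1$ by (4.6). In view of (4.5), the identity (4.7) is the expansion of the determinant of size $k+1$ along its last column.

For (4.8) we may take $f$ real with $\|f\|_\infty=1$. Suppose first that $\nu$ is real and $\|\nu\|\le3\varepsilon_1$. By (4.5), $e(x)=E(\nu,x)f$ is a real solution of $\Delta e=e\nu$ that vanishes at every $q_i$. By (4.6), $|e|\le12k$ on $B_*$. So $e/(18kH_\nu1)$ is bounded by $1$, has the growth property, and has $k$ zeros on an edge. Theorem 3.8(c) gives $|e|\le Cke^{-ck^{1/4}}$ on $B_0$.

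For complex $\nu$, consider the function
$$\xi\mapsto E(\operatorname{Re}\nu+\xi\operatorname{Im}\nu,x)f.$$
It is holomorphic and bounded by $12k$ on $|\xi|\le2$, and it is bounded by $Cke^{-ck^{1/4}}$ on $[-1,1]$. The two constants theorem in the slit disc gives (4.8) at $\xi=\sqrt{-1}$. Q.E.D.

## §5. Exponentials and power series

We first treat exponentials. It costs nothing to let the eigenvalue vary from point to point.

**Theorem 5.1.** *Let $U$ be connected and open, let $V\in L^1_{\rm loc}(U)$ be complex valued, and let $u\not\equiv0$ solve $\Delta u=Vu$ on $U$. Then*

(a) *there is no $x_0\in U$ at which $\max_{B(x_0,r)}|u|=O(r^N)$ for every $N$;*

(b) *the zeros of $u$ on any one edge have no limit point in $U$;*

(c) *the zero set of $u$ has measure zero.*

*Proof:* Suppose (a) or (b) fails at $x_0$. Take $R$ so small that $\overline\Omega\subset U$ and $\nu=V\mu$ satisfies $\|\nu\|\le\varepsilon_1$. Theorem 4.3 gives
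$$\max_{B_0}|u|\le C(k)\Theta^{-1}\max_i|u(q_i)|+Ce^{-ck^{1/4}}\max_{\overline\Omega}|u|.$$
If (b) fails, choose the $q_i$ among the zeros, so that the first term on the right vanishes. If (a) fails, note that $B(x_0,r)$ contains an edge of length at least $cr$, and space the $q_i$ equally along it. By Proposition 4.2(c), the first term tends to $0$ as $r\to0$. In both cases, letting $k\to\infty$ gives $u=0$ on $B_0$.

The radius $R$ can be chosen uniformly for $x_0$ in a compact subset of $U$. So the interior of the zero set is closed in $U$, and $u\equiv0$, a contradiction. Finally, if (c) failed, then (2.5) would show that (a) fails at a density point of the zero set. Q.E.D.

Now take $\nu=z\mu$, and write $\zeta(z)$, $L_i(z,x)$, $E(z,x)$ and $D(z)$. Let $G$ be the Green's operator of $\Omega$, so that $H_{z\mu}=(I+zG)^{-1}H$ for small $z$. By (4.5), $L_i(z,\cdot)/\zeta(z)$ is an exponential that equals $1$ at $q_i$ and $0$ at the other chosen points. We define the *monomials* $P_{ji}$ by
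$$L_i(z,x)/\zeta(z)=\sum_{j=0}^\infty z^jP_{ji}(x).$$
Comparing coefficients shows that $P_{0i}$ is harmonic, $\Delta P_{ji}=P_{(j-1)i}$, and
$$\Delta^{j'}P_{ji}(q_{i'})=\delta_{jj'}\delta_{ii'}.$$
So they are polynomials on $\Omega$ dual to the jets. They depend on $q_1,\dots,q_k$.

**Theorem 5.2.** *Suppose $|\Delta^ju|\le A^j$ near $\overline\Omega$ for all $j$, and $R\le cA^{-1/d_w}$. Then on $B_0$*
$$\Big|u(x)-\sum_{i=1}^k\sum_{j=0}^\infty\Delta^ju(q_i)P_{ji}(x)\Big|\le Ce^{-ck^{1/4}},\tag{5.1}$$
*and the series converge absolutely and uniformly.*

*Proof:* The condition on $R$ makes $\|z\mu\|\le\varepsilon_1$ for $|z|\le2A$. So $|P_{ji}|=O((2A)^{-j})$ and $\|G\|\le1/(8A)$. Iterating $u=Hu-G\Delta u$ gives $u=\sum_n(-G)^nH\Delta^nu$, and the same holds for each $\Delta^ju$.

Divide (4.7) by $\zeta(z)$ and regard it as an identity between power series in $z$ whose coefficients are linear functionals of $f$. Apply the coefficient of $z^n$ to $f=\Delta^nu|_{\partial\Omega}$, and sum over $n$. The left side becomes $u(x)$, and the middle term becomes the double sum in (5.1). By (4.8) and Cauchy's estimate, the last term is at most $Ce^{-ck^{1/4}}\sum2^{-n}$. Q.E.D.

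## §6. The identity theorem

When $s>0$ we can no longer divide by $\zeta$, which may have zeros. We will use instead the fact that all the terms of (4.7) are entire.

Let $\Psi(z)=\sum\Psi_nz^n$ be entire of order at most $1/s_*$, so that $\Psi_n=O((n!)^{-s'})$ for every $s'<s_*$. For analytic $u$ we define $\Psi(\Delta)u=\sum\Psi_n\Delta^nu$. Since $(n+j)!\le2^{n+j}n!\,j!$, this function is again analytic, and it inherits property (ii) or (iii) of Section 1 from $u$. Products of entire functions correspond to compositions.

**Theorem 6.1.** *Let $u$ be analytic on a connected open set $U$. If (i), (ii) or (iii) holds, then $u\equiv0$.*

*Proof:* Suppose first that (ii) or (iii) holds at $x_0$. Take $R$ so small that $\overline\Omega\subset U$, and fix $s<s_*$ for which (1.2) holds on $\overline\Omega$. Constants may now depend on $u$ and $\Omega$.

We begin by transferring (4.7) to analytic functions. The proof of (4.5), with $g(\cdot,y)$ in place of $Hf$, gives Fredholm's formula
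$$N(z):=D(z)(I+zG)^{-1}=D(z)I-z\langle G^Y\rangle_{z\mu},$$
where $G^Y$ is the Green's operator of $\Omega\setminus Y$. By (4.4), the Taylor coefficients of $N$, as operators on $C(\overline\Omega)$, satisfy $\|N_n\|\le C^n(n!)^{-s_*}$. Also $N_n+N_{n-1}G=D_nI$. Since $H\Delta^nu=\Delta^nu+G\Delta^{n+1}u$, we obtain
$$\sum_nN_nH\Delta^nu=D(\Delta)u=:w.\tag{6.1}$$
The same identity holds with $\Delta^ju$ and $\Delta^jw$ in place of $u$ and $w$.

Multiplying (4.7) by $D(z)$ gives an identity of power series,
$$\zeta(z)N(z)Hf(x)=\sum_iL_i(z,x)N(z)Hf(q_i)+D(z)E(z,x)f.$$
Apply the coefficient of $z^n$ to $f=\Delta^nu|_{\partial\Omega}$ and sum over $n$. All sums converge absolutely by (4.4) and (4.6). Using (6.1), we find for $x\in B_0$ that
$$\zeta(\Delta)w(x)=\sum_{i=1}^k\sum_nL_{i,n}(x)\,\Delta^nw(q_i)+\sum_nE_n(x)\,\Delta^nw,\tag{6.2}$$
where the subscript $n$ denotes a Taylor coefficient.

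Next we let $k\to\infty$. The functional $E_n(x)$ has norm at most $8kC^n(n!)^{-s_*}$, by (4.4) and (4.6). It also has norm at most $C^{n+1}e^{-ck^{1/4}}$, by (4.8) and Cauchy's estimate. Take the geometric mean of these bounds with weights $1-\vartheta$ and $\vartheta$, where $\vartheta>0$ and $(1-\vartheta)s_*>s$. It follows that the last sum in (6.2) tends to $0$ as $k\to\infty$, uniformly in $x$ and in the choice of the $q_i$.

In case (ii) we choose the $q_i$ from the given sequence, and the double sum vanishes. In case (iii) we choose them in $B(x_0,r)$ as in the proof of Theorem 5.1. By Proposition 4.2(c) and the flatness of $w$, the double sum is at most $1/k$ when $r=r(k)$ is small enough.

Thus, writing $\zeta_k$ for the $k$th function $\zeta$, we have $\zeta_k(\Delta)w\to0$ on $B_0$. Now $\zeta_k(0)=1$, and the Taylor coefficients of $\zeta_k$ are bounded by $C^n(n!)^{-s_*}$ *independently of $k$*. So a subsequence converges coefficientwise to some $\zeta_\infty$. The function $\Psi=\zeta_\infty D$ has order at most $1/s_*$, and
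$$\Psi(0)=1,\qquad\Psi(\Delta)u=0\ \text{ on }B_0.$$

We now remove the zeros of $\Psi$ one at a time, as in the classical theory of differential equations of infinite order. Since $1/s_*<1$, Hadamard's theorem gives $\Psi(z)=\prod_l(1-z/z_l)$, where the product may be finite or empty. Put
$$\Psi^{[m]}(z)=\prod_{l>m}(1-z/z_l),\qquad u_m=\Psi^{[m]}(\Delta)u.$$
Let $O=\{d(\cdot,x_0)<R\}$, so that $u_0=0$ on $O$. If $u_{m-1}=0$ on $O$, then $\Delta u_m=z_mu_m$ there. Since $u_m$ inherits (ii) or (iii), Theorem 5.1 gives $u_m=0$ on $O$. So every $u_m$ vanishes on $O$.

The coefficients of $\Psi^{[m]}$ tend to those of the constant $1$. They are dominated by those of $\prod(1+z/|z_l|)$, which also has order at most $1/s_*$. Hence $u_m\to u$, and $u=0$ on $O$. Condition (iii) holds at every interior point of the zero set, and $R$ can be chosen locally uniformly. So $u\equiv0$ on $U$.

It remains to show that (i) implies (iii). Let $Z$ be the zero set of $u$, and let $x$ be a density point of $Z$. By (2.5), $\max_{B(x,r)}|u|=o(r^{d_w})$. On the other hand, the Green's function of the open ball of radius $r$, with pole at $x$, has integral at least $cr^{d_w}$ by (2.2) and (2.3). So (2.4) and the continuity of $\Delta u$ give $\Delta u(x)=0$. By induction, all $\Delta^ju$ vanish almost everywhere on $Z$.

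Fix a density point $x_0$ of $Z$, and let (1.2) hold near it. Put
$$m(r)=\sup_j\ (2A)^{-j}(j!)^{-s}\max_{B(x_0,r)}|\Delta^ju|.$$
For $j\le1/r$ apply (2.5) to $\Delta^ju$, noting that $r^{d_w}(j+1)^s$ is bounded. For $j>1/r$ use (1.2). This gives
$$m(r)\le C\varepsilon(r)m(2r)+A2^{-1/r}.$$
Since $\varepsilon(r)\to0$, it follows that $m(r)=O(r^N)$ for every $N$, which is (iii). Q.E.D.

For example, every level set of a nonconstant analytic function on a connected open set has measure zero.

Because $s_*>1$, the theorem also applies to evolution equations. Let $J$ be an open interval and $\kappa\in\mathbb C$. For a continuous $u$ on $U\times J$ and $\chi\in C_c^\infty(J)$, put $u_\chi=\int u(\cdot,t)\chi(t)\,dt$. We say that $\Delta u=\kappa\,\partial_tu$ if $\Delta u_\chi=-\kappa u_{\chi'}$ on $U$ for all $\chi$. This includes the heat and Schrödinger equations, with no condition on $\partial U$.

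**Corollary 6.2.** *Let $U$ be connected and open, and let $\Delta u=\kappa\,\partial_tu$ on $U\times J$. Then $u\equiv0$ in each of the following cases:*

(a) *$u=0$ on $\omega\times J$ for a set $\omega$ of positive measure;*

(b) *$u=0$ on $\omega\times J$ for a subset $\omega$ of an edge with a limit point in $U$;*

(c) *for some $x_0\in U$ and every $N$, $\sup_{B(x_0,r)\times J}|u|=O(r^N)$.*

*Proof:* Fix $1<s<s_*$. There are approximate identities $\chi\in C_c^\infty(J)$ with $|\chi^{(j)}|\le A^{j+1}(j!)^s$, where $A$ depends on $\chi$. Since $\Delta^ju_\chi=(-\kappa)^ju_{\chi^{(j)}}$, the function $u_\chi$ is analytic and satisfies (i), (ii) or (iii). Hence $u_\chi\equiv0$. Q.E.D.

Our last result is an uncertainty principle. It compares the norm of a sum of eigenfunctions with its norm on a set that need only be spread out on the scale of many wavelengths. The division into good and bad cells follows Kovrijkine [Ko].

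**Corollary 6.3.** *For every $L\ge1$ and $\gamma>0$ there is $C(L,\gamma)$ with the following property. Let $n\ge0$, and let $\omega\subset K$ satisfy $\mu(\omega\cap Q)\ge\gamma\mu(Q)$ for every cell $Q$ of level $n$. Then*
$$\int_K|f|^2d\mu\le C(L,\gamma)\int_\omega|f|^2d\mu$$
*for every linear combination $f$ of Neumann eigenfunctions with eigenvalues at most $\lambda=L3^{nd_w}$.*

*Proof:* Put $u_{Q,j}=(2\lambda)^{-j}(\Delta^jf)\circ\phi_Q$. By (2.1), $\Delta u_{Q,j}=2Lu_{Q,j+1}$ on $U=K\cap(0,1)^2$, which is a connected open set of full measure. Write $\|u\|_{\mathcal F}^2$ for the sum of the energy and the squared $L^2$ norm. By (2.1) and the spectral theorem,
$$\sum_Q\sum_j\|u_{Q,j}\|_{\mathcal F}^2\le3L\sum_Q\|u_{Q,0}\|_2^2.$$
Call $Q$ *good* if $\sum_j\|u_{Q,j}\|_{\mathcal F}^2\le6L\|u_{Q,0}\|_2^2$. The good cells carry at least half of $\int|f|^2d\mu$. So it suffices to prove the inequality on each good cell.

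If this failed, we would have a sequence of families $(u_j)_{j\ge0}$ with
$$\|u_0\|_2=1,\qquad\|u_j\|_{\mathcal F}^2\le6L,\qquad\Delta u_j=2Lu_{j+1}\ \text{ on }U,$$
together with sets of measure at least $\gamma$ over which the integral of $|u_0|^2$ tends to $0$. By (2.1), a subsequence converges uniformly for each $j$. The limit of $u_0$ is analytic on $U$, has norm $1$, and vanishes on a set of measure at least $\gamma$. This contradicts Theorem 6.1. Q.E.D.
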